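\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\G{\mathbf{G}}
\newcommand\GG{\mathcal{G}}
\newcommand\OO{\mathcal{O}}
\newcommand\DD{\mathcal{D}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fr{\mathfrak{r}}
\newcommand\eps{\varepsilon}
\newcommand\GL{\operatorname{GL}}
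\newcommand\SL{\operatorname{SL}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\End{\operatorname{End}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\gap{\operatorname{gap}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\vol{\operatorname{vol}}

\begin{document}

\title{Expansion in linear groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a finitely generated linear group over a global field of positive characteristic gives expanders modulo all ideals if and only if the identity component of its Zariski closure is perfect. The group need not be semisimple, and there is no condition on the characteristic or on the ideals. The proof uses an isoperimetric form of the Bourgain--Gamburd method and a sum-product theorem which passes from an auxiliary prime to an arbitrary modulus.
\end{abstract}

\section{Introduction and statement of results}

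In this paper we determine which linear groups over a global field of positive characteristic have expanding congruence quotients. Fix a prime $p$. A \emph{function field} is a finite extension $F$ of $\F_p(t)$. A \emph{ring of integers} in $F$ is the ring of all elements having no pole outside a given finite non-empty set of places; the basic example is $\F_p[t]$. Every finitely generated subgroup of $\GL_d(F)$ lies in $\GL_d(\OO)$ for some ring of integers $\OO$.

\begin{definition}[Expansion]
Let $\Gamma$ be generated by a finite symmetric set $S\ni 1$, and let $\mu$ be the uniform probability measure on $S$. For a finite quotient $G$ of $\Gamma$ put $\gap(G)=1-\lambda$, where $\lambda$ is the largest eigenvalue of $f\mapsto\mu*f$ on the functions of mean zero on $G$. (The trivial group has gap $1$.) A family of finite quotients \emph{expands} if their gaps are bounded away from $0$.
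\end{definition}

This says that the Cayley graphs form a family of expanders, and it does not depend on $S$. Here is our main result.

\begin{theorem}[Super-approximation in positive characteristic]\label{main}
Let $\OO$ be a ring of integers in a function field, and let $\Gamma\le\GL_d(\OO)$ be finitely generated. The images of $\Gamma$ in $\GL_d(\OO/\fq)$, as $\fq$ ranges over all non-zero ideals of $\OO$, expand if and only if the identity component of the Zariski closure of $\Gamma$ is perfect.
\end{theorem}

Breuillard, Green, Guralnick and Tao \cite{bggt} proved that random pairs expand in finite simple groups of Lie type of bounded rank, and recorded the conjecture that all generating pairs do. The case of maximal ideals in Theorem \ref{main} gives such uniformity in one-parameter families.

\begin{corollary}[Uniform expansion along curves]\label{curves}
Let $\G$ be a connected perfect linear algebraic group over $\overline{\F}_p$. Let $X\subset\G^k$ be an irreducible curve whose generic point generates a Zariski-dense subgroup. Then the Cayley graphs of the finite groups generated by the tuples in $X(\overline{\F}_p)$ form a family of expanders.
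\end{corollary}

At the other extreme, powers of one prime give a criterion for compact groups.

\begin{corollary}[Compact groups]\label{compact}
Let $k$ be a local field of characteristic $p$. Let $\Gamma\le\GL_d(k)$ be finitely generated and relatively compact, with entries in a subfield of transcendence degree at most one over $\F_p$. Then $\Gamma$ acts on its closure with a spectral gap if and only if the identity component of its Zariski closure is perfect.
\end{corollary}

The closest earlier results known to us are the following.
\begin{enumerate}
\item Bourgain and Gamburd \cite{bg} treated Zariski-dense subgroups of $\SL_2(\Z)$ modulo primes. After \cite{bgs,varju}, Salehi Golsefidy and Varj\'u \cite{sgv} showed that perfectness is the right criterion for square-free moduli in characteristic zero. Bounded exponents and prime powers are the subject of \cite{sg1,sg2}.
\item For arbitrary integer moduli, Bourgain and Varj\'u \cite{bv} treated $\SL_d$, He and de Saxc\'e \cite{hs} treated simple groups, and Tang and Zhang \cite{tz} treated $\SL_2\times\SL_2$ and the special affine group of the plane.
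\item In positive characteristic, Bradford \cite{bradford} considered $\SL_2(\F_p[t])$, and Longo and Salehi Golsefidy \cite{lsg} considered absolutely almost simple groups. Their moduli are square-free, with restrictions on the degrees of the prime factors.
\item Becker and Breuillard \cite{bb} showed that very few generating pairs of a simple group of bounded rank can fail to expand. They point out that their method gives expansion modulo primes of prime degree, or modulo most primes, and they state the case of all prime ideals as open.
\end{enumerate}

Three difficulties are particular to positive characteristic. First, $\OO/\fq$ can have many large subrings, and so the congruence quotients have many large subgroups. Second, there is no logarithm, and the Lie algebra may be degenerate: $\mathfrak{sl}_2$ is nilpotent when $p=2$. Third, strong approximation fails for perfect groups. For instance, let $\gamma'$ denote the derivative in $t$, and embed $\SL_3(\F_p[t])$ by
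\[
\gamma\mapsto\begin{pmatrix}\gamma&\gamma'\\0&\gamma\end{pmatrix}.
\]
The Zariski closure is $\SL_3\ltimes\mathfrak{sl}_3$, but the closure in the congruence topology meets the unipotent radical trivially. Our argument is arranged so that it never classifies subgroups and never uses perfectness of the Lie algebra. It needs strong approximation only for semisimple groups.

\medskip
\emph{Remark.} We do not prove the conjecture that all generating pairs expand uniformly. The constant in Corollary \ref{curves} depends on the curve, and we have not made it effective.

\medskip
\textsc{Notation.} The degree of an ideal $\fa$ of finite index is $\deg\fa=\log_p|\OO/\fa|$. We write $\mu^{(m)}$ for the $m$th convolution power of $\mu$.

We usually argue with a sequence of counterexamples and a scale $Q\to\infty$. The index is suppressed, and all limits and assertions are taken along a non-principal ultrafilter. An object is \emph{fixed} if it does not depend on the index. The constants in $O(\cdot)$ and $\ll$, and the small positive constants $c$, are fixed. We put $\ell=\log_pQ$. We write $X\lesssim Y$ for $X\le Q^{o(1)}Y$, and $X\approx Y$ for $X\lesssim Y\lesssim X$.

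\section{An outline of the argument}\label{outline}

The core of the proof concerns the following groups.

\begin{definition}[Standard groups]
Let $K_1,\dots,K_r$ be function fields, and let $\G_i$ be a simply connected absolutely almost simple group over $K_i$. Let $\Lambda\le\prod_i\G_i(K_i)$ be finitely generated, and let $\Sigma$ be the finite set of places of the $K_i$ at which $\Lambda$ is unbounded. We call $\Lambda$ \emph{standard} if its closure $\hat\Lambda$ in the adelic points of the $\G_i$ away from $\Sigma$ is open.
\end{definition}

In that case $\hat\Lambda$ is compact, $\Lambda$ is Zariski-dense in each $\G_i$, and each $K_i$ has a place in $\Sigma$. Subgroups of finite index are again standard.

Suppose that we have embeddings $\sigma_j\colon K_{i(j)}\to F$ into a function field, such that $\Lambda$ has Zariski-dense image in
\[
\mathbf P=\prod_j\G_{i(j)}\times_{\sigma_j}F .
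\]
The restriction to $\Lambda$ of a rational representation of $\mathbf P$ over $F$ is called \emph{algebraic}. After a finite extension of $F$, its composition factors are algebraic and absolutely irreducible. A \emph{lattice} in it is a $\Lambda$-stable, finitely generated, spanning submodule over some ring of integers of $F$.

Theorem \ref{main} will follow from two propositions.

\begin{proposition}[Semisimple case]\label{semisimple}
If $\Lambda$ is standard, then the finite continuous quotients of $\hat\Lambda$ expand.
\end{proposition}

\begin{proposition}[Abelian extensions]\label{extension}
Let $\Gamma$ be a finitely generated group mapping onto a standard group $\Lambda$, and let $V$ be a lattice in an algebraic representation. For each $\eps_0>0$ there is $\eps>0$ with the following property. Let $G$ be a finite quotient of $\Gamma$ with an abelian normal subgroup $M$. Suppose that the $\Gamma$-module $M$ is a subquotient of $V/\fa V$ for some ideal $\fa\ne0$. If $\gap(G/M)\ge\eps_0$, then $\gap(G)\ge\eps$.
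\end{proposition}

We show in Section \ref{machine-sec} that a failure of expansion produces a small approximate subgroup $H$ which contains an almost invariant set. In particular $H$ contains the generators, and this replaces the usual non-concentration estimate on subgroups. The contradiction always comes from showing that $H$ is large.

Proposition \ref{extension} is proved in Section \ref{ext-sec}, and moduli with bounded exponents are treated in Section \ref{sqfree-sec}. Section \ref{sp-sec} contains the sum-product theorem. In Section \ref{normal-sec} we deduce from it that $H$ nearly contains the normal closure of each of its elements that lies deep in the congruence filtration. Section \ref{all-sec} finishes Proposition \ref{semisimple}, separating small and large exponents as in \cite{bv}. Section \ref{general-sec} treats general linear groups.

We use the following known facts.
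\begin{itemize}
\item[(F1)] If $\Gamma_1$ has finite index in $\Gamma$, then a family of finite quotients of $\Gamma$ expands if and only if the images of $\Gamma_1$ in them expand. See for example \cite[Corollary 17]{sg1}.
\item[(F2)] If $\rho(\Gamma)$ is a Zariski-dense subgroup of a non-trivial connected semisimple group, then $\mu^{(m)}(\gamma\ker\rho)\le e^{-cm}$ for all $\gamma$ and $m$. This is the Tits alternative together with Kesten's theorem.
\item[(F3)] Let $\psi$ be a map between finite groups such that $\psi(xy)=\psi(x)\psi(y)$ for all but a proportion $10^{-4}$ of pairs. Then $\psi$ agrees with a homomorphism outside a set of proportion at most $10^{-2}$ \cite{bclr}.
\item[(F4)] For each $c>0$ there are $k,k'$ as follows. If $A\subset\F_q$ has $|A|\ge q^c$ and lies in no dilate of a proper subfield, then every element of $\F_q$ is a sum of $k$ products of $k'$ elements of $A$ \cite{glibichuk}.
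\end{itemize}

By (F1) we may shrink $\Lambda$ when proving Proposition \ref{semisimple}. Let $\OO=\bigoplus_i\OO_i$ be the ring of elements of $\bigoplus_iK_i$ that are integral outside $\Sigma$. Take a smooth affine model of the $\G_i$ over $\OO$, and dilate it until its adelic integral points form a principal congruence subgroup contained in $\hat\Lambda$ (see \cite[\S\S3.2, 7.1]{neron}). In this way we may assume in Sections \ref{sqfree-sec}, \ref{normal-sec} and \ref{all-sec} that
\begin{equation}\label{model}
\hat\Lambda=\GG(\hat\OO)
\end{equation}
for a smooth closed subgroup scheme $\GG\subset\GL_d$ over $\OO$.

Write $\fg=\bigoplus_i\fg_i$ for the Lie algebra of $\GG$. For an ideal $\fq$ of finite index put $G_\fq=\GG(\OO/\fq)$, and let $\GG[\fq]$ be the kernel of the surjection $\hat\Lambda\to G_\fq$. Smoothness gives
\begin{equation}\label{layer}
\GG[\fa]/\GG[\fb]\cong\fa\fg/\fb\fg\qquad\text{whenever }\fa\mid\fb\mid\fa^2 .
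\end{equation}

\section{An isoperimetric expansion machine}\label{machine-sec}

For a subset $A$ of a finite quotient of $\Gamma$, put $\partial A=\sum_{s\in S}|sA\setminus A|$. We call $A$ \emph{$\eps$-invariant} if it is non-empty and $\partial A\le\eps|A|$.

\begin{proposition}[The machine]\label{machine}
Let $G$ be a sequence of finite quotients of $\Gamma$ with $|G|\le Q^{O(1)}$. Suppose that $\mu$ has an eigenvalue $1-o(1)$ in an irreducible representation of $G$ of dimension $D$. Then there is a symmetric set $H\subset G$ with the following properties.
\begin{enumerate}
\item $|H^C|\lesssim|H|\lesssim|G|/D$ for every fixed $C$.
\item $H\supset B\cup BB^{-1}$ for some $o(1)$-invariant set $B$. Moreover $H$ contains the image of $S$, and $\mu^{(m)}(H)\ge(1-o(1))^m$ uniformly for all even $m$.
\item Fix $\eps_0>0$. In every quotient of $G$ of gap at least $\eps_0$, a random element of $B$ is within $o(1)$ of uniform in total variation, and $H$ maps onto the quotient.
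\end{enumerate}
\end{proposition}

The proof uses multiplicities as in \cite{sx,bg}, and a counting argument of Tao \cite{tao}. The idea of intersecting an extremal set with its translates is familiar from Hamidoune's isoperimetric method.

\begin{proof}
\emph{Step 1: a small almost invariant set.} Let $\lambda$ be the eigenvalue. Choose $m$ with $\log Q=o(m)$ and $\lambda^m\gtrsim1$. Let $f=\mu^{(m)}$, viewed as a function on $G$ with counting measure. Since $\lambda$ has multiplicity at least $D$ in the regular representation,
\[
\|f\|_2^2\ge D\lambda^{2m}/|G|\gtrsim D/|G|.
\]
The ratios $\|\mu^{(j+1)}\|_2/\|\mu^{(j)}\|_2$ are non-decreasing, so
\[
\|\mu*f\|_2/\|f\|_2\ge|G|^{-1/2m}=1-o(1).
\]
As $1\in S$, this forces $\|f(s\,\cdot)-f\|_2=o(\|f\|_2)$ for $s\in S$. By Cauchy--Schwarz the sets $A_r=\{f^2>r\}$ satisfy $\int_0^\infty\partial A_r\,dr=o(\|f\|_2^2)$. With $\sqrt{r_0}=\|f\|_2^2/2$ we also have
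\[
\int_{r_0}^\infty|A_r|\,dr\ge\|f\|_2^2-\sqrt{r_0}\,\|f\|_1=\|f\|_2^2/2 .
\]
So some $A_r$ with $r\ge r_0$ is $o(1)$-invariant, and $|A_r|\le r_0^{-1/2}\lesssim|G|/D$.

\emph{Step 2: a minimal one.} Let $\vol(\eps)$ be the least size of an $\eps$-invariant set. Let $\nu$ be the supremum, over fixed $\eps>0$, of $\lim\log\vol(\eps)/\log Q$. Every $o(1)$-invariant set has size $\gtrsim Q^\nu$, so $Q^\nu\lesssim|G|/D$ by Step 1. Letting $\eps$ tend to $0$ slowly, we obtain an $\eps$-invariant set $A$ with $0<\eps=o(1)$ and $|A|\approx Q^\nu$.

\emph{Step 3: small doubling.} Put $A(g)=A\cap Ag$. Counting pairs of elements of $A$ gives
\[
\sum_g|A(g)|=|A|^2,\qquad\sum_g\partial A(g)\le2\eps|A|^2 .
\]
Call $g$ \emph{good} if $A(g)$ is $\sqrt\eps$-invariant. Then $y^{-1}x$ is good for all but $o(|A|^2)$ pairs $x,y\in A$. For good $g$ we have $|A(g)|\ge\vol(\sqrt\eps)\gtrsim|A|$. Hence there are $\lesssim|A|$ good elements.

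Let $A'$ consist of those $x\in A$ such that $y^{-1}x$ is good for at least two thirds of all $y\in A$. Then $|A'|=(1-o(1))|A|$, so $A'$ is $o(1)$-invariant. For $x,x'\in A'$, the identity $x^{-1}x'=(y^{-1}x)^{-1}(y^{-1}x')$ gives at least $|A|/3$ representations by pairs of good elements. Thus $|A'^{-1}A'|\lesssim|A|$. We replace $A$ by $A'$, and adjust $\eps$ and the notion of good element accordingly.

\emph{Step 4: the approximate subgroup.} Put
\[
\alpha=\frac{\vol(\sqrt\eps)}{|A|\log Q}\gtrsim1,\qquad H_0=\{h:|A\cap hA|\ge\alpha|A|\}.
\]
Fix $a\in A$. If $h_1,\dots,h_C\in H_0$, each $h_j$ can be written in at least $\alpha|A|$ ways as $x_jy_j^{-1}$ with $x_j,y_j\in A$. This gives at least $(\alpha|A|)^C$ distinct factorisations
\[
a^{-1}h_1\cdots h_Ca=(a^{-1}x_1)(y_1^{-1}x_2)\cdots(y_C^{-1}a)
\]
into $C+1$ elements of $A^{-1}A$. Therefore $|H_0^C|\lesssim|A|$.

Now choose $g$ with probability $|A(g)|/|A|^2$, and then choose $x,y$ independently and uniformly from $A(g)$. A given pair $x,y\in A$ lies in $A(g)$ for exactly $|A\cap xy^{-1}A|$ values of $g$. So the probability that $g$ is good and $xy^{-1}\notin H_0$ is at most $\alpha|A|/\vol(\sqrt\eps)=o(1)$. Hence, for some good $g$ and some $y$, the set $B=A(g)y^{-1}\cap H_0$ contains almost all of $A(g)y^{-1}$. It is therefore $o(1)$-invariant, and $|B|\gtrsim|A|$.

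Take $H=H_0^2$. Then (i) holds, and $S\subset BB^{-1}\subset H$. For even $m$, Jensen's inequality gives
\[
\mu^{(m)}(BB^{-1})\ge\frac{\langle\mu^{(m)}*1_B,1_B\rangle}{|B|}\ge\Big(\frac{\langle\mu*1_B,1_B\rangle}{|B|}\Big)^m,
\]
which proves (ii). In (iii), the square root of the projected measure is almost invariant in $\ell^2$, and so is close to a constant. In particular $B$ covers more than half of the quotient, and $BB^{-1}$ covers all of it.
\end{proof}

Let $H$ be as above. A \emph{section} is a quotient $N'/N''$ of normal subgroups of $G$. Let $Y_C$ be the image of $H^C\cap N'$ in it.

For any normal subgroup $N$ we have $|H^2\cap N|\ge|H|/|HN/N|$ and $|H^C\cap N|\le|H^{C+1}|/|HN/N|$. Hence $|H^C\cap N|\approx|H^2\cap N|$ for fixed $C\ge2$. We also have
\[
|Y_C|\,|H^2\cap N''|\le|H^{C+2}\cap N'|,\qquad|H^C\cap N'|\le|Y_C|\,|H^{2C}\cap N''| .
\]
Therefore
\begin{equation}\label{sections}
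|Y_C|\approx|H^2\cap N'|\,/\,|H^2\cap N''|\qquad(C\ge2\text{ fixed}).
\end{equation}
We call the section \emph{full} if $|Y_C|\approx|N'/N''|$. By \eqref{sections} this does not depend on $C$. Moreover, if $N''\le N\le N'$ are normal, then $N'/N''$ is full if and only if $N'/N$ and $N/N''$ are both full.

\section{Abelian extensions}\label{ext-sec}

The next lemma is an abstract relative of the theorem of Lindenstrauss and Varj\'u \cite{lv} on affine groups.

\begin{lemma}\label{abstract}
Let $M$ be an abelian normal subgroup of a finite quotient $G$ of $\Gamma$. Suppose that, for each character $\xi$ of $M$, every element of the group generated by the conjugates of $\xi$ is a product of at most $k$ of these conjugates. If $\gap(G/M)\ge\eps_0>0$, then $\gap(G)$ is bounded below in terms of $S$, $k$ and $\eps_0$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples, and put $\bar G=G/M$. We use probability measures on $G$ and $\bar G$. Call $u$ \emph{almost invariant} if $\|u(s\,\cdot)-u\|_2=o(1)$ for $s\in S$. Say that $u$ has \emph{type} $\xi$ if $u(xm)=\xi(m)u(x)$ for all $x\in G$ and $m\in M$.

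Right translations commute with $\mu$, so there is an almost invariant unit vector $u$ of some type $\xi_0\ne1$. The function $|u|$ lives on $\bar G$, and so it is close to $1$. We may therefore assume that $|u|=1$ everywhere. After dividing by the common kernel of the conjugates of $\xi_0$, we may assume that they generate the dual group $\hat M$. Note that $M\ne1$.

By multiplying at most $k$ right translates of $u$, we obtain for each $\xi\in\hat M$ a function $u_\xi$ of type $\xi$ and modulus $1$. These functions are almost invariant, uniformly in $\xi$. The product $u_\xi u_{\xi'}\overline{u_{\xi\xi'}}$ lives on $\bar G$, so its mean has modulus $1-o(1)$. Put
\[
\phi(x,y)=\E_\xi\,u_\xi(x)\overline{u_\xi(y)} .
\]
By orthogonality, $\sum_{m\in M}|\phi(xm,y)|^2=1$ for all $x,y$, and
\begin{align*}
\E_{x,y}\sum_m\phi(xm,y)^2\,\overline{\phi(xm,y)}&=\E_{\xi,\xi'}\big|\E_x\,u_\xi u_{\xi'}\overline{u_{\xi\xi'}}\big|^2=1-o(1),\\
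\E_{x,y}\sum_m|\phi(sxm,y)-\phi(xm,y)|^2&=\E_\xi\|u_\xi(s\,\cdot)-u_\xi\|_2^2=o(1).
\end{align*}
Fix a typical $y$. Let $\sigma(\bar x)$ be a point of the coset $\bar x$ at which $|\phi(\cdot,y)|$ is largest. By the first line, this largest value is $1-o(1)$ on almost all cosets. By the second, $\sigma(s\bar x)=s\sigma(\bar x)$ for almost all $\bar x$ and all $s\in S$.

It follows that, for each $\bar g$, the function $\bar x\mapsto\sigma(\bar x)^{-1}\sigma(\bar x\bar g)$ changes along only $o(|\bar G|)$ edges of the Cayley graph. Since $\bar G$ expands, this function takes a single value $\psi(\bar g)$ on a proportion $1-o(1)$ of $\bar G$, uniformly in $\bar g$. Hence $\psi\colon\bar G\to G$ is a homomorphism.

Fixing a typical $\bar x$, we see that almost all values of $\sigma$ lie in one coset $g\psi(\bar G)$. Each $s\in S$ maps some point of this coset back into it, and so preserves it. Thus $\psi(\bar G)=G$, which contradicts $M\ne1$.
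\end{proof}

To verify the hypothesis we need the structure of the ring spanned by an irreducible group. Let $\rho\colon\Lambda\to\GL_n(F)$ be a non-trivial absolutely irreducible algebraic representation of a standard group. Let $E$ be the additive span of $\rho(\Lambda)$, let $Z_0$ be its centre, and let $Z\subset F$ be the fraction field of $Z_0$.

\begin{lemma}\label{order}
The field $Z$ is a function field. There is a basis $e_1,\dots,e_{n^2}\in E$ of $\Mat_n(F)$, with coordinate functions $f_l$, and there are non-zero $b,t\in Z_0$, such that the following hold.
\begin{enumerate}
\item Each map $x\mapsto bf_l(x)\cdot1$ has the form $x\mapsto\sum_ja_jxa_j'$ with $a_j,a_j'\in E$. In particular $bf_l(E)\subset Z_0$.
\item The poles of $t$ in $F$ are exactly the places at which $\rho(\Lambda)$ is unbounded.
\item $Z_0$ has finite index in the integral closure $R$ of $\F_p[t]$ in $Z$, and $\bigoplus_lZ_0e_l$ has finite index in $E$.
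\end{enumerate}
\end{lemma}

\begin{proof}
By Burnside's theorem $E$ spans $\Mat_n(F)$, so it is a prime ring with a polynomial identity. By Posner's theorem \cite{rowen}, $ZE$ is central simple over $Z$, and hence $ZE\otimes_ZF=\Mat_n(F)$. Since $E$ is infinite, so is $Z$, which is therefore a function field. Take for the $e_l$ a $Z$-basis of $ZE$ lying in $E$. Every $Z$-linear endomorphism of a central simple algebra is a sum of maps $x\mapsto axa'$. Clearing denominators gives (i).

By (i), the sets $\rho(\Lambda)$, $E$ and $Z_0$ are unbounded at the same finitely many places. If $t_1,t_2\in Z_0$, then for suitable exponents $t_1^{n_1}+t_2^{n_2}$ has a pole wherever $t_1$ or $t_2$ does. This gives (ii). Finally $\F_p[t]\subset Z_0\subset R$, and $R$ is a finitely generated $\F_p[t]$-module in which $Z_0$ has full rank. Together with (i), this gives (iii).
\end{proof}

\begin{lemma}[Bounded additive generation]\label{width}
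There is $k$ such that, for every lattice $V$ in $\rho$ and every $\fa\neq0$, each element of $E$ acts on $V/\fa V$ as a sum of at most $k$ elements of $\rho(\Lambda)$.
\end{lemma}

\begin{proof}
Discard the factors of $\mathbf P$ that act trivially, so that $\rho$ is a finite morphism. Let $\A$ and $\A_Z$ be the adeles of $F$ and of $Z$ away from the poles of $t$. Thus $\A=F\otimes_Z\A_Z$. Finite morphisms are proper on points over local fields. So each place occurring in $\A$ lies, under each $\sigma_j$, over a place outside $\Sigma$. Hence $\rho$ extends continuously to $\hat\Lambda\to\GL_n(\A)$.

We first show that the entries of $\rho(\hat\Lambda)$ generate $\A$ as an $F$-algebra. Let $i=i(1)$, and let $\A_i$ be the adeles of $K_i$ away from $\Sigma$. Let $f$ be a matrix coefficient of the adjoint representation of $\G_i$ whose differential at $1$ is not zero. The group $\hat\Lambda$ contains a product $\prod_vU_v$ of open subgroups of the $\G_i(K_{i,v})$, almost all of which are the full groups of integral points.

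By Hensel's lemma, $f(U_v)$ contains a neighbourhood of $f(1)$ for every $v$, and it contains $f(1)+\fp_v$ for almost every $v$. By the Lang--Weil estimate, $f(U_v)$ meets a positive proportion of the residue classes modulo $\fp_v$, uniformly for almost all $v$. So (F4) applies to these classes with $k,k'$ independent of $v$. We can choose coordinates independently at the different places. Hence the $K_i$-algebra generated by $f(\hat\Lambda)$ is open in $\A_i$, and so equals $\A_i$.

The geometric points of $\ker\rho$ are central. Therefore some Frobenius twist of the adjoint representation of the first factor is trivial on the group scheme $\ker\rho$, and so factors through $\rho(\mathbf P)\subset\SL_n$. In other words, for some $a$, the function $\sigma_1(f)^{p^a}$ is a polynomial over $F$ in the entries of $\rho$. The $F$-algebra generated by the entries of $\rho(\hat\Lambda)$ thus contains $\sigma_1(\A_i)^{p^a}$. This set spans $\A$ over $F$, because $F$ is finite over $\sigma_1(K_i)^{p^a}$.

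The values $f_l(\rho(g))$, for $g\in\hat\Lambda$, lie in $\A_Z$. Since $\A=F\otimes_Z\A_Z$, it follows that they generate $\A_Z$ as a $Z$-algebra. Let $\mathcal R$ be the additive span of $\rho(\hat\Lambda)$; it is a $\sigma$-compact ring. By Lemma \ref{order}(i), every element of $\A_Z$ is carried into $\mathcal R$ by some non-zero element of $Z_0$. By Baire's theorem $\mathcal R\cap\A_Z$ is open in $\A_Z$. So $\mathcal R$ is open, and hence closed, in $\bigoplus_l\A_Ze_l$. It is therefore the closure of $E$, which is compact.

A second application of Baire's theorem shows that, for some $k$, every element of $\mathcal R$ is a sum of at most $k$ elements of $\rho(\hat\Lambda)$. The lemma follows by continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extension}]
Extend $F$ and intersect the lattice with a composition series. This filters $M$ by a bounded number of normal subgroups of $G$, and reduces us to an absolutely irreducible representation. If it is trivial, apply Lemma \ref{abstract} with $k=p$. Otherwise apply it with the $k$ of Lemma \ref{width}.
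\end{proof}

\section{Moduli with bounded exponents}\label{sqfree-sec}

Let $\Lambda$ be as in \eqref{model}. For all but finitely many places $v$, the group $\GG(\OO/\fp_v)$ is quasisimple with centre of bounded order. Let $T_v$ be its simple quotient. We need four published results on the finite simple groups $T$ of Lie type and bounded rank.
\begin{itemize}
\item[(a)] Non-trivial irreducible representations have dimension at least $|T|^c$ \cite{ls}.
\item[(b)] If $A$ generates $T$, then $A^3=T$ or $|A^3|\ge|A|^{1+c}$ \cite{bgt,ps}.
\item[(c)] There is $c_0>0$ such that any three subsets of size greater than $|T|^{1-c_0}$ have product $T$ \cite{gowers,np}.
\item[(d)] $|\chi(x)|\ll|T|^{-c}\chi(1)$ for $x\ne1$ and every non-trivial irreducible character $\chi$ \cite{gluck}.
\end{itemize}

\begin{proposition}\label{products}
The groups $T_P=\prod_{v\in P}T_v$, for finite sets $P$ of non-exceptional places, expand.
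\end{proposition}

The use of regular trees below comes from \cite{bgs,varju}. The use of approximate homomorphisms comes from \cite{bourgain,tz}.

\begin{proof}
Take a sequence of counterexamples $G=T_P$, and put $Q=|G|$. We may assume that the offending representation is non-trivial on every factor, so that $D\ge Q^c$ by (a). Let $H$ and $B$ be given by Proposition \ref{machine}. Thus $|H|\lesssim Q^{1-c}$.

We first note that
\begin{equation}\label{dioph}
\text{for every $P'\subset P$, the image of $H$ in $T_{P'}$ has size $\gg|T_{P'}|^c$.}
\end{equation}
Indeed, for some $i$ the places of $K_i$ in $P'$ have total degree $\Delta\gg\log|T_{P'}|$. For $\gamma\in S^m$, the entries of $\Ad\gamma$ on $\fg_i$ have height $O(m)$. So if $m$ is a small multiple of $\Delta$, distinct matrices of this kind remain distinct modulo those places. By (F2) and Proposition \ref{machine}(ii), exponentially many of them come from $H$.

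\emph{One place.} If $|P|=1$, then (b) and \eqref{dioph} contradict Proposition \ref{machine}(i), because $H\supset S$. So the groups $T_v$ expand.

\emph{Many places.} Give $P'\subset P$ the weight $w(P')=\lim\log|T_{P'}|/\log Q$. Call $P'$ \emph{covered} if $H^{O(1)}$ maps onto $T_{P'}$. The empty set is covered. We shall enlarge any covered set $P_0$ with $w(P_0)<1$ to a covered set of weight at least $w(P_0)+c(1-w(P_0))$, where $c$ depends only on $\Lambda$ and $S$. This implies $|H|\gtrsim Q$, which is a contradiction.

Choose a section $\sigma\colon T_{P_0}\to H^{O(1)}$. For random $x,y\in T_{P_0}$, consider
\[
\sigma(x)\sigma(y)\sigma(xy)^{-1}\qquad\text{and}\qquad s\sigma(x)\sigma(sx)^{-1}\quad(s\in S).
\]
All these elements are trivial on $P_0$. Let $v\in P\setminus P_0$, and suppose that each of them is trivial at $v$ with probability greater than $1-10^{-4}$. Then (F3) gives a homomorphism $T_{P_0}\to T_v$ which carries the image of each $s$ to the image of $s$. This is impossible, since $\Lambda$ maps onto $T_{P_0}\times T_v$. By averaging, we find $z\in H^{O(1)}$ which is trivial on $P_0$ and non-trivial at every place of a set $P_1$ with $w(P_1)\gg1-w(P_0)$.

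Let $Y_C$ be the projection to $T_{P_1}$ of the elements of $H^C$ that are trivial on $P_0$. By \eqref{sections}, $|Y_C|\approx|Y_2|$. Put $j=(\max_i\dim\G_i)^2$. For $v\in P_1$, the conjugates of $z$ by $S^j$ span the same subspace of $\End(\fg/\fp_v\fg)$ as the whole conjugacy class. So their common centraliser in $T_v$ is trivial. Thus an element of $T_{P_1}$ is determined by its action on these boundedly many conjugates, and \eqref{dioph} gives $|Y_2|\gtrsim|T_{P_1}|^c$.

Order $P_1$, and view a subset of $T_{P_1}$ as the tree of its prefixes. Pigeonhole dyadically, from the last level to the first. This gives $Y\subset Y_2$ in which every prefix ending just before $v$ has the same number $b_v$ of extensions. The loss in size is $\prod_vO(\log|T_v|)=Q^{o(1)}$, because there are only finitely many places of each degree. For the same reason $|P_1|=o(\log Q)$. So $\prod_vb_v\approx|Y_2|$.

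Let $X,X'$ be uniform in $Y$ and let $g$ be uniform in $B$, all independent. By the chain rule for Shannon entropy,
\begin{equation}\label{chain}
\log|Y_6|\ge\Ent(XgX'g^{-1}\mid g)\ge\sum_{v\in P_1}\Ent\big(X_vg_vX_v'g_v^{-1}\mid g,X_{<v},X'_{<v}\big).
\end{equation}
Given the prefixes, $X_v$ and $X_v'$ have laws $\alpha$ and $\beta$ which are uniform on sets of size $b_v$. Let $\beta^h$ be the conjugate of $\beta$ by a uniform $h\in T_v$. Plancherel's formula, Schur's lemma and (d) give
\[
\E_h\|\alpha*\beta^h\|_2^2=\frac1{|T_v|}\sum_\chi\chi(1)\|\hat\alpha(\chi)\|_{\rm HS}^2\,\frac{\E_{y,y'\sim\beta}\chi(y^{-1}y')}{\chi(1)}\ll\frac1{|T_v|}+\frac1{b_v^2}+\frac1{b_v|T_v|^c}.
\]
By the case of one place and Proposition \ref{machine}(iii), $g_v$ is within $o(1)$ of uniform. So, by Jensen's inequality, the $v$th term of \eqref{chain} is at least
\[
\log b_v+c\min\big(\log b_v,\log(|T_v|/b_v)\big)-o(\log|T_v|)-O(1).
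\]
Since $|Y_6|\approx\prod_vb_v$, the sum of these minima is $o(\log Q)$.

Let $P_2=\{v\in P_1:b_v>|T_v|^{1-c_0}\}$. It follows that $\prod_{v\notin P_2}b_v\approx1$, and so $w(P_2)\gg w(P_1)$. Keep one branch at each node whose level is outside $P_2$. This shows that the projection of $Y$ to $T_{P_2}$ contains a tree with branching numbers $b_v$. Applying (c) one coordinate at a time, we see that the cube of this projection is $T_{P_2}$. Hence $P_0\cup P_2$ is covered.
\end{proof}

\begin{corollary}\label{bounded}
For each $L$, the groups $G_\fq$ for which all exponents of $\fq$ are at most $L$ expand.
\end{corollary}

\begin{proof}
Lemma \ref{abstract} restores the centres of the quasisimple groups, since their product has bounded exponent. The exceptional places are restored by applying (F1) twice, with $\Gamma_1$ the kernel of reduction at those places. This settles square-free $\fq$. Now apply \eqref{layer} and Proposition \ref{extension} at most $L$ times for each factor $\G_i$.
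\end{proof}

\section{A sum-product theorem for all moduli}\label{sp-sec}

Let $R$ be a fixed ring of integers in a function field, and let $\Omega$ be its set of places at infinity. Normalise the absolute values so that $\deg x:=\deg(xR)=\sum_{u\in\Omega}\log_p|x|_u$. The \emph{height} of $x$ is $\max_{u\in\Omega}\log_p^+|x|_u$. Fix $t\in R$ with a pole at every $u\in\Omega$, and a finite set $\Theta\ni1,t$ which generates the ring $R$.

Let $W\subset R$ be a sequence of sets containing $\Theta$. Assume that there is a fixed $c>0$ such that
\begin{equation}\label{rich}
\text{for every fixed $\tau>0$, $W$ has at least $Q^{c\tau}$ elements of height at most $\tau\ell$.}
\end{equation}
Call a set \emph{accessible} if, for some fixed $C$, each of its elements is a sum of at most $C$ products of at most $C$ elements of $W$.

\begin{theorem}\label{sumproduct}
Fix $0<\alpha\le1$, and let $\fa\ne0$ be a sequence of ideals with $\deg\fa=O(\ell)$. Then there is an accessible set of size $\gtrsim|R/\fa|^{1-\alpha}$ whose elements have height at most $\deg\fa$ and are distinct modulo $\fa$.
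\end{theorem}

In characteristic zero, sum-product theorems for general moduli are proved in \cite{bourgain,tzsp}. We exploit the heights, and the factorisation of $\fa$ plays no part. The elements are built as digit expansions in an accessible radix. The radix is divisible by an auxiliary prime, modulo which every digit is available.

\begin{lemma}[Choice of radix]\label{radix}
There is a fixed $C_0$ such that the following holds for all fixed $\tau,\eta>0$. There are a prime $\fr$ of degree $h=(\tau+o(1))\ell$, an accessible set $\DD_1$ of representatives for $R/\fr$, and accessible elements $\beta,\beta'\in\fr$, all of height at most $C_0h$, such that
\[
|\beta|_u\ge1\quad(u\in\Omega),\qquad\deg(\beta R+\beta'R)\le(1+\eta)h .
\]
\end{lemma}

\begin{proof}
Take any prime of the required degree. Elements of height less than $h/|\Omega|$ are distinct modulo $\fr$, and $\Theta$ lies in no dilate of a proper subfield of $R/\fr$. So \eqref{rich} and (F4) give an accessible section $d\colon R/\fr\to R$ of height $O(h)$. The implied constant does not depend on $\tau$. We take $d(1)=1$, and let $\DD_1$ be the image of $d$.

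For $u\in\Omega$ choose $x$ maximising $|d(x)|_u$. Then $\kappa_u=t\,d(x)-d(tx)$ lies in $\fr$, and $|\kappa_u|_u>1$. Let $k$ be large and fixed. Put $\beta=\sum_ua_u\kappa_u$, where the $a_u$ are independent random polynomials in $\F_p[t]$ of degree less than $k$. Distinct polynomials are at distance at least $1$ at each $u$, so $|\beta|_u<1$ with probability at most $p^{-k}$. We may therefore fix $\beta$ with $|\beta|_u\ge1$ for all $u$.

To find $\beta'$, choose $x,y\in R/\fr$ at random. Let $\kappa\in\fr$ be a random one of the elements
\[
d(x)+d(y)-d(x+y),\qquad d(x)+1-d(x+1),\qquad\theta d(x)-d(\theta x)\quad(\theta\in\Theta).
\]
We claim that, for every prime $\fp$, we have $\kappa\notin\fr\fp$ with probability at least $c_1=10^{-4}/(|\Theta|+2)$. If not, then by (F3) the map $d$ agrees modulo $\fr\fp$, at 99 per cent of the points, with an additive map $\phi\colon R/\fr\to R/\fr\fp$. The other two tests give $\phi(1)=1$, and $\phi(\theta x)=\theta\phi(x)$ for more than half of all $x$, hence for all $x$. So $\phi$ is $R$-linear and $\fr\subset\fr\fp$, which is absurd.

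Put $\beta'=\sum_{j\le k}a_j\kappa_j$, where the $\kappa_j$ are independent copies of $\kappa$ and the $a_j$ are fresh random polynomials as before. Let $\Delta$ be the product of all non-zero polynomials in $\F_p[t]$ of degree less than $k$. Suppose that $\kappa_j\notin\fr\fp$. Given the other variables, at most one value of $a_j$ makes the $\fp$-adic valuation of $\beta'\fr^{-1}$ exceed that of $\Delta$. Summing over the primes dividing $\beta\fr^{-1}$, we get
\[
\E\deg(\beta R+\beta'R)\le h+\deg\Delta+\big((1-c_1)^k+p^{-k}\big)\deg\beta .
\]
Since $\deg\beta=O(h)$, this is at most $(1+\eta)h$ if $k$ is large enough. The choice of $k$ changes the heights only by $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sumproduct}]
The assertion is trivial for $\alpha=1$. We assume it for $\alpha$ and all $\fa$, and deduce it for $(1-c_2/4)\alpha$, where $c_2=1/(C_0|\Omega|)$. This suffices. We may suppose that $\deg\fa\gg\ell$, since otherwise one element will do.

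Apply Lemma \ref{radix} with $\eta=\alpha/2$ and with $\tau$ small. Note that $c_2\deg\beta\le h\le\deg\beta$. Let $\fb=\beta(\beta R+\beta'R)^{-1}$. Then $\beta\mid\beta'x$ if and only if $x\in\fb$. Let $\DD_2$ be the set which our assumption provides for $\fb$, and put
\[
\DD=\DD_1+\beta'\DD_2 .
\]
These $|\DD_1||\DD_2|$ elements are distinct modulo $\beta$. Their heights are at most $C_1h$, where $C_1$ does not depend on $\tau$. Moreover
\begin{align*}
\log_p|\DD|&\ge h+(1-\alpha)\big(\deg\beta-(1+\eta)h\big)-o(\ell)\\
&\ge(1-\alpha+c_2\alpha/2)\deg\beta-o(\ell).
\end{align*}

Let $j$ be maximal with $j\deg\beta+|\Omega|C_1h<\deg\fa$; it is bounded. The sums $\sum_{0\le i<j}d_i\beta^i$ with $d_i\in\DD$ are accessible and distinct. Since $|\beta|_u\ge1$, each of them has absolute value at most $p^{C_1h}|\beta|_u^j$ at $u$. So their heights are at most $\deg\fa$. Their non-zero differences have degree less than $\deg\fa$, and therefore do not lie in $\fa$.

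There are $|\DD|^j$ such sums, and $j\deg\beta\ge\deg\fa-O(h)$. This is enough if $\tau$ is sufficiently small.
\end{proof}

\section{Normal closures}\label{normal-sec}

In this section $\Lambda$ is as in \eqref{model}, $G=G_\fq$ and $Q=|\OO/\fq|$. We let $H$ be a set with the properties listed in Proposition \ref{machine}, and we let $\tilde H$ be its preimage in $\Lambda$.

\begin{lemma}[Modules are full]\label{modules}
Let $\rho$ be a fixed non-trivial absolutely irreducible algebraic representation, with additive span $E$. Let $M=N'/N''$ be a section of $G$ which is an $E$-module under conjugation. Suppose that it is generated by the images of $O(1)$ elements of $H^{O(1)}\cap N'$. Then $M$ is full.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{order}. Let $W\subset R$ consist of $\Theta$ and the elements $bf_l(\rho(\gamma))$ with $\gamma\in\tilde H$. By (F2) and Proposition \ref{machine}(ii), the set $\rho(\tilde H\cap S^m)$ has at least $e^{cm}$ elements for even $m$. So one of the coordinates takes at least $e^{cm/n^2}$ values on it, all of height $O(m)$. Thus \eqref{rich} holds.

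Some non-zero $a\in\F_p[t]$ of degree $O(\ell)$ annihilates $M$. Fix $\alpha>0$. By Theorem \ref{sumproduct}, an accessible set has density at least $Q^{-\alpha}$ in $R/aR$. Multiply this set by a fixed non-zero element of $Z_0$ which clears the denominators coming from $\Theta$. Its density changes by a bounded factor. By Lemma \ref{order}(i), and because $S\subset\tilde H$, its elements are now bounded sums of elements of $\rho(\tilde H^{O(1)})$.

By Lemma \ref{order}(iii), such bounded sums therefore have density $\gg Q^{-n^2\alpha}$ in $E/aE$. Applying them to the generators of $M$ and adding, we find that some $Y_C$ has density $\gg Q^{-O(\alpha)}$ in $M$. Since $\alpha$ is arbitrary, \eqref{sections} shows that $M$ is full.
\end{proof}

\begin{proposition}[Deep elements have full normal closure]\label{closure}
Let $z\in H^{O(1)}$. Suppose that the entries of $z-1$ generate an ideal $I$ of $\OO/\fq$ with $I^J=0$, where $J$ is fixed. Then the normal closure $N$ of $z$ in $G$ is full.
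\end{proposition}

\begin{proof}
We filter $N$ by means of a universal group, which does not depend on $\fq$ or $z$. Let $\mathbf x=(x_{ab})$ be a $d\times d$ matrix of indeterminates, and put
\[
\OO^+=\OO[x_{ab}]/(x_{ab})^J,\qquad\Lambda^+=\langle\Lambda,1+\mathbf x\rangle\le\GL_d(\OO^+).
\]
Let $\mathcal N$ be the normal closure of $1+\mathbf x$ in $\Lambda^+$. The substitution $\mathbf x\mapsto z-1$ maps $\Lambda^+$ onto $G$ and $\mathcal N$ onto $N$. It maps each fixed element of $\Lambda^+$ into $H^{O(1)}$.

Filter $\mathcal N$ by the powers of the ideal $(x_{ab})$. Each layer is centralised by $\mathcal N$, and embeds in a direct sum of copies of the modules $\Mat_d(\OO_i)$. Refine the filtration using composition series over finite extensions of the $K_i$. We obtain a fixed finite chain of normal subgroups of $\Lambda^+$. Each of its layers is a $\Lambda$-submodule of a lattice in an absolutely irreducible representation $\rho$ of some $\G_i$.

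If $\rho$ is non-trivial, then $\rho(\Lambda)$ is unbounded exactly at the places over $\Sigma$. By Lemma \ref{order}(ii), the lattice is then finitely generated over the subring $\F_p[t]\subset E$. So the layer is a finitely generated $E$-module, and its generators are fixed elements of $\Lambda^+$.

Let $N=N_0\ge N_1\ge\dots\ge N_m=1$ be the image of this chain. Then $[N_j,N]\le N_{j+1}$. By Lemma \ref{modules}, each $N_j/N_{j+1}$ is either full or central in $G/N_{j+1}$.

We prove by induction on $j$ that $N/N_j$ is full. Assume this for $j$. We need only consider the case in which $N_j/N_{j+1}$ is central. The idea is to move this central layer to the top of the chain. Starting from $U_j=N_{j+1}$, we construct normal subgroups $U_j\le U_{j-1}\le\dots\le U_0$ of $G$ such that
\[
[N_i,G]\le U_i\le N_i\qquad\text{and}\qquad U_i/N_{j+1}\text{ is full}.
\]

Suppose that $U_{i+1}$ has been found. As $N_{i+1}/U_{i+1}$ is central, the map $x\mapsto[x,z]$ is a homomorphism
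\[
N_i/N_{i+1}\to N_{i+1}/U_{i+1}.
\]
Let $U'/U_{i+1}$ be its image. The source is full and $z\in H^{O(1)}$, so the image is full. Modulo $U_{i+1}$ we have $[x,gzg^{-1}]=[g^{-1}xg,z]$ for all $g\in G$, and hence $[N_i,N]\le U'$. In particular $N_i/U'$ is abelian. Therefore
\[
(x_s)_{s\in S}\mapsto\prod_{s\in S}[x_s,s]
\]
is a homomorphism $(N_i/N_{i+1})^S\to N_i/U'$. Its image is $U_i/U'$, where $U_i=[N_i,G]U'$, and it is full for the same reason. This completes the construction.

Finally $N/U_0$ is central in $G/U_0$, so it is generated by $z$. The order of $z$ is at most $p^J$. Hence $N/U_0$ is full, and so is $N/N_{j+1}$.
\end{proof}

\section{Arbitrary moduli}\label{all-sec}

We keep the normalisation \eqref{model}. Let $\mathcal A\subset\End(\fg)$ be the $\OO$-span of $\Ad\Lambda$. Fix finitely many $\gamma_j\in\Lambda$ whose images span $\mathcal A$. Lengths are word lengths with respect to $S$.

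\begin{lemma}\label{short}
Let $\Xi\subset\Lambda$ satisfy $\mu^{(m)}(\Xi)\ge(1-o(1))^m$ for all even $m$, and let $\Phi$ be a finite quotient of $\Lambda$. Then $\Xi^{-1}\Xi$ contains an element of length $O(1+\log|\Phi|)$ which is trivial in $\Phi$ and non-central in every $\G_i$.
\end{lemma}

\begin{proof}
Take independent $\gamma,\gamma'$ with law $\mu^{(m)}$. With probability at least $(1-o(1))^{2m}/|\Phi|$, both lie in $\Xi$ and they agree in $\Phi$. By (F2), $\gamma^{-1}\gamma'$ is central in some $\G_i$ with probability at most $re^{-cm}$. Take $m$ to be a large multiple of $1+\log|\Phi|$.
\end{proof}

\begin{lemma}\label{conductor}
Let $\gamma\in\Lambda$ have length $m$ and be non-central in $\G_i$. Then $\mathcal A(\Ad\gamma-1)\fg_i\supset\fc\fg_i$ for some ideal $\fc\neq0$ of $\OO_i$ of degree $O(m)$.
\end{lemma}

\begin{proof}
The adjoint representation of $\G_i$ has no trivial quotient. To see this, work over an algebraic closure. An invariant functional vanishes on the root spaces. It then vanishes on the vectors $h_\alpha$, because $\Ad(x_\alpha(1))e_{-\alpha}=e_{-\alpha}+h_\alpha-e_\alpha$. The $h_\alpha$ span the Lie algebra of the maximal torus, since $\G_i$ is simply connected.

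The span of $\mathcal A(\Ad\gamma-1)\fg_i$ over $K_i$ is a subrepresentation. The element $\gamma$ acts trivially on the quotient, and hence so does $\G_i$. So this module has full rank. It is generated by a bounded number of vectors of height $O(m)$, and a non-zero minor bounds its index by $p^{O(m)}$.
\end{proof}

The \emph{level} of an irreducible representation $\pi$ of $\hat\Lambda$ is the largest ideal $\fq$ with $\GG[\fq]\subset\ker\pi$. For $\fq=\prod\fp_v^{n_v}$ put $\fq^-=\prod\fp_v^{\lfloor n_v/2\rfloor}$.

\begin{lemma}\label{level}
Let $\pi$ have level $\fq$. There is a quotient $X_\pi$ of the $\mathcal A$-module $\fg$ with the following properties.
\begin{enumerate}
\item Its annihilator in $\OO$ is $\fq^-$.
\item The kernel of $\pi$ acts trivially on it.
\item $\Lambda$ acts on it through a group of order at most $(\dim\pi)^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
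By \eqref{layer}, $M=\GG[\fq/\fq^-]/\GG[\fq]$ is isomorphic to $\fg/\fq^-\fg$. Let $M_0$ be the largest $\OO$-submodule of $M\cap\ker\pi$, and put $X_\pi=M/M_0$. Then (i) follows from the definition of the level. If $g\in\ker\pi$, then $(g-1)M$ is an $\OO$-submodule contained in $\ker\pi$. This gives (ii).

Let $\xi$ be a character of $M$ occurring in $\pi$. It has at most $\dim\pi$ conjugates. So the elements $g$ which fix all the $\xi\circ\gamma_j$ form a subgroup of index at most $(\dim\pi)^{O(1)}$. For such $g$, the character $\xi$ vanishes on $\mathcal A(g-1)M$, and hence so do all its conjugates. By Clifford's theorem $\mathcal A(g-1)M\subset M_0$. This gives (iii).
\end{proof}

\begin{lemma}[Quasirandomness]\label{quasi}
If $\pi$ has level $\fq$, then $\deg\fq\ll1+\log\dim\pi$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{short} with $\Xi=\Lambda$ to the action on $X_\pi$, and then apply Lemma \ref{conductor} in each factor. This gives $\deg\fq^-\ll1+\log\dim\pi$. The representation $\pi$ is a tensor product over the places. So fact (a) of Section \ref{sqfree-sec} gives the same bound for the total degree of the places with $n_v=1$.
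\end{proof}

\begin{proof}[Proof of Proposition \ref{semisimple}]
Suppose that $\mu$ has an eigenvalue $1-o(1)$ in a sequence of non-trivial irreducible representations of level $\fq$. Then $Q=|\OO/\fq|\to\infty$. By Proposition \ref{machine} and Lemma \ref{quasi}, we obtain $H\subset G=G_\fq$ with
\begin{equation}\label{small}
|H^3|\lesssim|G|Q^{-c}.
\end{equation}

Fix a large integer $L$. The constants in the bounds for degrees and lengths below do not depend on it. The torsion of $\End(\fg)/\mathcal A$ is finite, so we may assume that
\begin{equation}\label{saturate}
\mathcal A\cap\fp^L\End(\fg)\subset\fp\mathcal A\qquad\text{for every prime }\fp .
\end{equation}
Write $\fq=\fq_1\fq_2$, where $\fq_1$ collects the prime powers with exponent less than $L$. Put
\[
\fr=\prod_{\fp_v\mid\fq_2}\fp_v,\qquad\fm=\prod_{\fp_v\mid\fq_2}\fp_v^{\lceil n_v/L\rceil}.
\]
Both ideals have degree at most $2\ell/L$.

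By Lemma \ref{short} there is $z\in\tilde H^2$, of length $O(\ell/L)$, which is congruent to $1$ modulo $\fm$ and is non-central in every $\G_i$. By Zariski density, for each $i$ some commutator $[z,s_i]$ with $s_i\in S$ is non-central in $\G_i$. Let $\fc\subset\OO$ be the direct sum of the ideals which Lemma \ref{conductor} attaches to these commutators. Then $\deg\fc\ll\ell/L$.

By Corollary \ref{bounded} and Proposition \ref{machine}(iii), $H$ maps onto $G_{\fq_1\fr^L}$. So for each $s\in S$ there is $y_s\in\tilde H$ with
\[
y_s\equiv1\pmod{\fq_1},\qquad y_s\equiv s\pmod{\fr^L}.
\]
Each $[z,y_s]$ is congruent to $1$ modulo $\fq_1\fm$, and $(\fq_1\fm)^L\subset\fq$. By Proposition \ref{closure} its normal closure in $G$ is full. Hence the product $N$ of these normal closures is full. It lies in the second factor of $G=G_{\fq_1}\times G_{\fq_2}$.

We now bound the index of $N$ in that factor. Let $\pi$ be an irreducible representation of $G_{\fq_2}/N$. By Lemma \ref{level}(ii), $z$ commutes with every $y_s$ on $X_\pi$. By \eqref{saturate} and Nakayama's lemma, the elements $\Ad y_s$ generate the $\OO$-algebra $\mathcal A/\fq_2\mathcal A$. So $z$ commutes with every $s\in S$ on $X_\pi$, and therefore $\fc$ annihilates $X_\pi$. By Lemma \ref{level}(i), the level of $\pi$ divides $\fc^2\fr$.

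Since this holds for every $\pi$, the group $G_{\fq_2}/N$ is a quotient of $G_{\fc^2\fr}$. It thus has order at most $Q^{O(1/L)}$. Consequently
\[
|H^3|\ge|G_{\fq_1}|\,|H^2\cap N|\gtrsim|G|Q^{-O(1/L)} .
\]
For large $L$ this contradicts \eqref{small}.
\end{proof}

\section{The general case}\label{general-sec}

We need Pink's strong approximation theorem. The following statement combines \cite[Theorem 3.6]{pink1} and \cite[Theorem 0.2]{pink2}.

\begin{theorem}[Pink]\label{pink}
Let $\mathbf H_1,\dots,\mathbf H_n$ be absolutely simple adjoint groups over a function field $F$. Let $\Delta\le\prod_j\mathbf H_j(F)$ be finitely generated and Zariski-dense in each factor. Then there are
\begin{itemize}
\item a subring $\bigoplus_iK_i\subset F^n$, whose summands are function fields, with projections $\sigma_j\colon K_{i(j)}\to F$;
\item simply connected absolutely almost simple groups $\G_i$ over $K_i$;
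\item isogenies $\G_{i(j)}^{\rm ad}\times_{\sigma_j}F\to\mathbf H_j$,
\end{itemize}
such that $\Delta$ is the isomorphic image of a subgroup $\Delta'\le\prod_i\G_i^{\rm ad}(K_i)$ with the following property. The commutators of elements of $\Delta'$, lifted canonically to $\prod_i\G_i(K_i)$, generate a group whose closure is open in the adelic points away from the places where $\Delta'$ is unbounded.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By (F1) we may assume that the Zariski closure $\mathbf L$ of $\Gamma$ is connected. We may also replace $F$ by a finite extension, and $\OO$ by its integral closure, whenever convenient.

\emph{Necessity.} If $\mathbf L$ is not perfect, then $\Gamma$ has infinite image in the affine group $\mathbf L/[\mathbf L,\mathbf L]$. The quotient map is continuous at any finite place. So the closure of $\Gamma$ at that place has an infinite abelian profinite quotient. Abelian groups of unbounded order do not expand with a bounded number of generators.

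\emph{Sufficiency.} Let $\mathbf L$ be perfect and non-trivial, with unipotent radical $\mathbf U$. Then $\mathbf L/\mathbf U$ is semisimple. Apply Theorem \ref{pink} to the image of $\Gamma$ in its adjoint group. Let $\Lambda$ be the preimage of $\Delta'$ in $\prod_i\G_i(K_i)$. The map $\G_i(K_i)\to\G_i^{\rm ad}(K_i)$ has finite kernel, and its cokernel is abelian of finite exponent. So the image of $\Lambda$ has finite index in $\Delta'$, and $\Lambda$ is finitely generated. It contains the lifted commutators, and is therefore standard.

The isogenies lift to the simply connected covers. They give an isogeny $\mathbf P\to\mathbf L/\mathbf U$, with $\mathbf P$ as in Section \ref{outline}. The images of $\Lambda$ and $\Gamma$ in $\mathbf L/\mathbf U$ are commensurable. Since $\Lambda$ is residually finite, we can pass to subgroups of finite index so that these images are equal and $\Lambda$ embeds. Then $\Gamma$ maps onto $\Lambda$, and every representation of $\mathbf L/\mathbf U$ is an algebraic representation of $\Lambda$.

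Choose a flag of saturated $\Gamma$-submodules of $\OO^d$ whose quotients $V_1,\dots,V_k$ span absolutely irreducible representations. The radical $\mathbf U$ acts trivially on these. Let $G$ be the image of $\Gamma$ in $\GL_d(\OO/\fq)$, and let $\bar G$ be its image in $\prod_a\GL(V_a/\fq V_a)$.

The group $\Gamma$ is bounded at each finite place of $\OO$, and isogenies are proper. Hence all the places of the $K_i$ lying below such a place are outside $\Sigma$. So $\bar G$ is a continuous quotient of $\hat\Lambda$. By Proposition \ref{semisimple}, $\gap(\bar G)$ is bounded below independently of $\fq$.

Filter the kernel of $G\to\bar G$ by the distance from the diagonal. After refining, we get a chain of at most $k^2$ normal subgroups of $G$. Each layer embeds in $V/\fq V$, where $V$ is one of the lattices $\operatorname{Hom}(V_a,V_{a'})$. Applying Proposition \ref{extension} once for each layer completes the proof.
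\end{proof}

For Corollary \ref{curves}, choose a finite field of definition. Let $\OO$ be the normalisation of the coordinate ring of $X$, and let $\Gamma$ be generated by the generic tuple. Every point of $X(\overline{\F}_p)$ is a reduction of this tuple modulo a maximal ideal.

For Corollary \ref{compact}, we may assume that $\Gamma$ is infinite. Its entries then generate a function field, on which $k$ induces a place $v$. A subgroup of finite index lies in $\GL_d(\OO)$ for some ring of integers $\OO$ having $v$ as a finite place. Sufficiency follows from Theorem \ref{main} for the powers of $\fp_v$. The proof of necessity above used only one place, which we can take to be $v$.

\begin{thebibliography}{99}
\small

\bibitem{bb} O. Becker and E. Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.

\bibitem{bclr} M. Ben-Or, D. Coppersmith, M. Luby and R. Rubinfeld, \emph{Non-abelian homomorphism testing, and distributions close to their self-convolutions}, Random Structures Algorithms 32 (2008).

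\bibitem{neron} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{bourgain} J. Bourgain, \emph{The sum-product theorem in $\Z_q$ with $q$ arbitrary}, J. Anal. Math. 106 (2008).

\bibitem{bg} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008).

\bibitem{bgs} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve, expanders, and sum-product}, Invent. Math. 179 (2010).

\bibitem{bv} J. Bourgain and P. Varj\'u, \emph{Expansion in $\SL_d(\Z/q\Z)$, $q$ arbitrary}, Invent. Math. 188 (2012).

\bibitem{bradford} H. Bradford, \emph{Expansion, random walks and sieving in $\SL_2(\F_p[t])$}, Israel J. Math. 215 (2016).

\bibitem{bggt} E. Breuillard, B. Green, R. Guralnick and T. Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015).

\bibitem{bgt} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).

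\bibitem{glibichuk} A. Glibichuk, \emph{Sums of powers of subsets of an arbitrary finite field}, Izv. Math. 75 (2011).

\bibitem{gluck} D. Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra 174 (1995).

\bibitem{gowers} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008).

\bibitem{hs} W. He and N. de Saxc\'e, \emph{Linear random walks on the torus}, Duke Math. J. 171 (2022).

\bibitem{ls} V. Landazuri and G. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).

\bibitem{lv} E. Lindenstrauss and P. Varj\'u, \emph{Spectral gap in the group of affine transformations over prime fields}, Ann. Fac. Sci. Toulouse Math. 25 (2016).

\bibitem{lsg} B. Longo and A. Salehi Golsefidy, \emph{Towards super-approximation in positive characteristic}, J. Lond. Math. Soc. 105 (2022).

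\bibitem{np} N. Nikolov and L. Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. 13 (2011).

\bibitem{pink1} R. Pink, \emph{Compact subgroups of linear algebraic groups}, J. Algebra 206 (1998).

\bibitem{pink2} R. Pink, \emph{Strong approximation for Zariski dense subgroups over arbitrary global fields}, Comment. Math. Helv. 75 (2000).

\bibitem{ps} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016).

\bibitem{rowen} L. Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem{sg1} A. Salehi Golsefidy, \emph{Super-approximation, I: $p$-adic semisimple case}, Int. Math. Res. Not. (2017).

\bibitem{sg2} A. Salehi Golsefidy, \emph{Super-approximation, II: the $p$-adic case and the case of bounded powers of square-free integers}, J. Eur. Math. Soc. 21 (2019).

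\bibitem{sgv} A. Salehi Golsefidy and P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012).

\bibitem{sx} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem{tzsp} J. Tang and X. Zhang, \emph{Sum-product phenomenon in quotients of rings of algebraic integers}, arXiv:2308.08867.

\bibitem{tz} J. Tang and X. Zhang, \emph{Super approximation for $\SL_2\times\SL_2$ and $\mathrm{ASL}_2$}, arXiv:2308.09982.

\bibitem{tao} T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008).

\bibitem{varju} P. Varj\'u, \emph{Expansion in $\SL_d(\OO_K/I)$, $I$ square-free}, J. Eur. Math. Soc. 14 (2012).

\end{thebibliography}

\end{document}
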